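\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fsl}{\mathfrak{sl}}
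\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\im}{Im}

\title{Non-existence of strongly convergent representations for non-uniform lattices of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove that the finite dimensional unitary representations of a non-uniform irreducible lattice of higher rank cannot converge strongly to the regular representation, unless possibly its Dynkin type is one of $A_1$, $A_2$, $A_3$, $B_2$, $C_3$, $D_4$.
No assumption is made on the rational rank.
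For example, no non-uniform lattice in $\SL_n(\R)$ with $n\ge5$ is purely matricial field.
The obstruction comes from theta series.
We show that every congruence representation of the lattice, restricted to one of finitely many modular subgroups, carries a non-zero holomorphic modular form of weight $1/2$.
The local ingredients are Mackey theory at almost all primes and the orbit method at the remaining primes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main theorems}

In this paper, we ask whether the regular representation of a lattice of higher rank can be approximated in operator norm by finite dimensional unitary representations.
For free groups, such an approximation was found by Haagerup and Thorbj{\o}rnsen \cite{HT05}.
Magee and de la Salle \cite{MdlS24} showed that there is none for $\SL_4(\Z)$.
We show that there is none for any non-uniform irreducible lattice of higher rank outside six small Dynkin types.
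Most of the work concerns lattices of rational rank one or two, such as $\SL_2$ over an order in a division algebra.

We do not use character tables or a classification of the representations of the finite quotients.
The arithmetic input consists of the theorems of Margulis, the finiteness of the congruence kernel, and the transformation law of unary theta series.

\subsection{Overview of the strong convergence problem and our results}

Let $\Gamma$ be a countable group and $\lambda_\Gamma$ its regular representation.
A sequence $\{\rho_n\}$ of finite dimensional unitary representations of $\Gamma$ \emph{converges strongly} to $\lambda_\Gamma$ if
\[
\lim_{n\to\infty}\|\rho_n(z)\|=\|\lambda_\Gamma(z)\|\qquad\text{for every } z\in\C[\Gamma].
\]
If such a sequence exists, $\Gamma$ is called \emph{purely matricial field}.
Examples include surface groups and limit groups \cite{LM22}, and right-angled Artin groups and closed hyperbolic $3$-manifold groups \cite{MT23}.
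We refer to \cite{Mag25} for a survey, including the applications to spectral gaps, and to \cite{GKMP26} for more recent examples.

In the negative direction, the closest earlier work is \cite{MdlS24}.
It is proved there that every finite dimensional unitary representation of $\SL_4(\Z)$ has a non-zero vector fixed by $\SL_2(\Z)$.
Since $\SL_2(\Z)$ is not amenable, no group containing $\SL_4(\Z)$ is purely matricial field.
This does not apply to lattices of rational rank at most two.
Moreover, an example of Deligne \cite[\S2]{MdlS24} shows that such fixed vectors need not exist in smaller groups.

The simple factors of a Lie group containing an irreducible lattice of higher rank all have the same absolute Dynkin type.
We call it the \emph{type} of the lattice.
Our first main result is the following.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a non-uniform irreducible lattice in a connected linear semisimple Lie group of real rank at least two without compact factors.
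Suppose that the type of $\Gamma$ is not one of
\begin{equation}\label{eq:types}
A_1,\quad A_2,\quad A_3,\quad B_2,\quad C_3,\quad D_4 .
\end{equation}
Then, for every $c>0$, there exists a non-zero $z\in\C[\Gamma]$ such that
\[
\|\rho(z)\|\ge c\,\|\lambda_\Gamma(z)\|
\]
for every non-zero finite dimensional unitary representation $\rho$ of $\Gamma$.
In particular, $\Gamma$ is not purely matricial field.
\end{theorem}

For instance, the theorem covers all non-uniform lattices in $\SL_n(\R)$ and $\SL_n(\C)$ with $n\ge5$, in $\SU(p,q)$ with $p\ge3$ and $q\ge2$, in $\Sp_{2n}(\R)$ with $n\ge4$, and in the exceptional groups of higher rank.

A vector fixed by $\SL_2(\Z)$ is the same thing as a vector valued holomorphic modular form of weight $0$.
We use forms of weight $1/2$ instead.
They still generate non-tempered representations, and there are many more of them.
Their existence is our second main result, Theorem \ref{thm:forms}.
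To produce a theta series $\sum_x f(x)e^{2\pi i tx^2\tau}$, we must find a constituent of a local Weil representation at every prime, and these must all belong to one rational number $t$.
We prove that almost all primes impose a condition only on the valuation of $t$, and that the remaining primes impose no condition after a bounded conjugation.

\subsection{Modular forms of weight $1/2$}\label{sec:cases}

Let $k$ be a number field and $G_1$ a simply connected, absolutely almost simple, isotropic $k$-group.
Set $G=\Res_{k/\Q}G_1$.
We consider the following four cases, in each of which we define a $\Q$-homomorphism $\varphi\colon\SL_2\to G$.
Write $\Q^3$ for the split ternary quadratic space, so that $\SO(\Q^3)=\PGL_2$.
\begin{itemize}
\item[(I)] {\bf Long root type.}
Either $G_1=\SL_3$, or $G_1$ is of exceptional type and the simple root $\alpha$ which is not orthogonal to the highest root $\beta$ is circled in the Tits index.
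The groups $U_{\pm\beta}$ generate a copy of $\SL_2$ over $k$, and $\varphi$ is obtained from $\SL_2\subset\Res_{k/\Q}\SL_2$.

\item[(II)] {\bf Quadratic type.}
$G_1=\Spin(V)$, where $V$ is an isotropic quadratic space of dimension at least $7$.
We write $V=(\Q^3\otimes\langle a\rangle)\perp V'$ with $V'$ isotropic at every finite place (Lemma \ref{lem:quadratic}), and let $\SL_2$ act on $\Q^3$.

\item[(III)] {\bf Hermitian type.}
$G_1$ is the simply connected cover of $\SU(V)$, where $V$ is an isotropic hermitian or skew-hermitian space of dimension $n\ge3$ over a division algebra $D$ with a non-trivial involution.
We suppose that $G_1$ is of type $A_r$ $(r\ge4)$, $C_r$ $(r\ge4)$, or $D_r$ $(r\ge5)$.
A hyperbolic plane and an anisotropic line orthogonal to it give a decomposition $V=(\Q^3\otimes\langle a\rangle)\perp V'$, and we let $\SL_2$ act on $\Q^3$.

\item[(IV)] {\bf Binary type.}
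$G_1$ is $\SL_2(D)$, or the special unitary group of the form $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ over $D$ for an involution of the second kind.
Here $D$ is a division algebra of degree $d\ge3$, and $\varphi$ is the inclusion of the matrices with rational entries.
\end{itemize}

Let $\HH$ be the upper half plane and $\Gamma(N)$ the principal congruence subgroup of $\SL_2(\Z)$.
Put $\theta(\tau)=\sum_{x\in\Z}e^{2\pi ix^2\tau}$ and $J(\delta,\tau)=\theta(\delta\tau)/\theta(\tau)$ for $\delta\in\Gamma(4)$.
Take a subgroup $\Lambda\subset\Gamma(4)$ of finite index and a finite dimensional unitary representation $(\sigma,V_\sigma)$ of $\Lambda$.
We denote by $\cM(\Lambda,\sigma)$ the space of holomorphic maps $F\colon\HH\to V_\sigma$ such that
\begin{equation}\label{eq:modular}
F(\delta\tau)=J(\delta,\tau)\,\sigma(\delta)F(\tau)\qquad(\delta\in\Lambda),
\end{equation}
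and such that $F^\delta(\tau)=(c\tau+d)^{-1/2}F(\delta\tau)$ is bounded on $\im\tau\ge1$ for every $\delta=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\Z)$.
For $g\in G$, set $\varphi_g(x)=g\varphi(x)g^{-1}$.

\begin{theorem}\label{thm:forms}
Let $G$ be a simply connected almost $\Q$-simple group which receives a non-trivial $\Q$-homomorphism from a group of Cases {\rm(I)--(IV)}, and let $\varphi\colon\SL_2\to G$ be the composite.
Take an open compact subgroup $K$ of $G(\A_f)$.
Then there exist a multiple $N$ of $4$ and a finite set $\cF\subset G(\Q)$ with the following properties.
\begin{itemize}
\item We have $\varphi_\gamma(\Gamma(N))\subset K$ for every $\gamma\in\cF$.
\item For every non-zero finite dimensional continuous unitary representation $\rho$ of $K$, there exists $\gamma\in\cF$ such that $\cM(\Gamma(N),\rho\circ\varphi_\gamma)\ne0$.
\end{itemize}
\end{theorem}

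\begin{proof}
By Theorem \ref{thm:global}, it is enough to verify the local conditions $(\mathrm A_p)$ for almost all $p$ and $(\mathrm B_p)$ for all $p$, which are stated in \S\ref{sec:conditions}.
These conditions pass from a group to any group into which it maps.
For Cases (I)--(IV), they are proved in Propositions \ref{prop:A} and \ref{prop:B}.
\end{proof}

\subsection{Application to lattices}

\begin{lemma}\label{lem:classification}
If the type of the isotropic group $G_1$ is not in \eqref{eq:types}, then Theorem \ref{thm:forms} applies to $G=\Res_{k/\Q}G_1$.
\end{lemma}

\begin{proof}
We use the classification in \cite{Tit66}.
The groups $\SL_n(D)$ with $n\ge3$ and the split groups $\Sp_{2r}$ with $r\ge4$ contain $\SL_3$.
Every other classical group under consideration belongs to Case (II), (III), or (IV).

The isotropic exceptional indices outside Case (I) are
\[
{}^1E_{6,2}^{28},\quad E_{7,1}^{78},\quad F_{4,1}^{21},\quad {}^2E_{6,1}^{29},\quad E_{7,1}^{48},\quad E_{8,1}^{91}.
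\]
The first has relative root system $A_2$, so it receives $\SL_3$ by \cite[Th\'eor\`eme 7.2]{BT65}.
The second does not occur over number fields.
The last four have relative root system $BC_1$.
Deleting the circled vertices from the extended Dynkin diagram, we see that their long relative root groups generate groups of type $B_4$, $D_5$, $D_6$, $D_8$ respectively, with the first vertex circled.
These belong to Case (II).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By the arithmeticity theorem \cite[Ch.~IX]{Mar91}, a subgroup $\Gamma_1$ of finite index in $\Gamma$ can be identified with an arithmetic subgroup of $G(\Q)$.
Here $G=\Res_{k/\Q}G_1$ is as in Lemma \ref{lem:classification} and has real rank at least two.
By superrigidity \cite[Ch.~VIII]{Mar91}, a finite dimensional unitary representation of $\Gamma_1$ agrees with a rational representation of $G$ on a subgroup of finite index.
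That subgroup contains non-trivial unipotent elements, and their images are both unipotent and unitary.
Hence the rational representation is trivial, and the unitary representation has finite image.

By Raghunathan \cite{Rag76,Rag86} (see also \cite[\S\S3, 5]{PrR08}), the map from the profinite completion $\widehat\Gamma_1$ to $G(\A_f)$ has finite kernel.
Its image is open by strong approximation.
We can therefore choose a subgroup $\Gamma_2\subset\Gamma_1$ of finite index whose profinite completion maps isomorphically onto an open compact subgroup $K$.
Every finite dimensional unitary representation of $\Gamma_2$ extends continuously to $K$.
Take $N$ and $\cF$ as in Theorem \ref{thm:forms}, and a subgroup $\Lambda\subset\Gamma(N)$ of finite index with $\varphi_\gamma(\Lambda)\subset\Gamma_2$ for all $\gamma\in\cF$.

Let $z_1,z_2,\dots$ be the non-zero elements of $\Q(\sqrt{-1})[\Gamma]$, rescaled so that $\|\lambda_\Gamma(z_i)\|=1$.
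Assume that for each $n$ there is a non-zero finite dimensional unitary representation $\rho_n$ with $\|\rho_n(z_i)\|\le1+1/n$ for all $i\le n$.
Then $\limsup_n\|\rho_n(z)\|\le\|\lambda_\Gamma(z)\|$ for every $z\in\C[\Gamma]$.
After passing to a subsequence, we have $\cM(\Lambda,\rho_n\circ\varphi_\gamma)\ne0$ for one fixed $\gamma$.
Since $\varphi_\gamma$ is injective on $\Lambda$, the representation $\lambda_\Gamma\circ\varphi_\gamma$ is a multiple of $\lambda_\Lambda$.
This contradicts Proposition \ref{prop:nontempered}.

Thus there is an $n$ such that every $\rho$ satisfies $\|\rho(z_i)\|>1+1/n$ for some $i\le n$.
For $z=\sum_{i\le n}(z_i^*z_i)^M$, we obtain $1\le\|\lambda_\Gamma(z)\|\le n$ and $\|\rho(z)\|\ge(1+1/n)^{2M}$.
The assertion follows by taking $M$ large.
\end{proof}

\begin{remark}
\begin{itemize}
\item The proof applies to every lattice of higher rank whose algebraic group is covered by Theorem \ref{thm:forms}.
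Among the types \eqref{eq:types}, this includes the groups of isotropic quadratic forms in eight variables and the groups receiving $\SL_3$.
In particular, it includes $\SL_3(\Z)$, about which a question is raised in \cite{MdlS24}.
\item We do not settle the other lattices of the types \eqref{eq:types}, and we do not treat uniform lattices.
The local statement we use can fail in small rank.
For example, let $\SL_2$ be embedded in the Siegel Levi subgroup of $\Sp_4$, and let $p\equiv1\bmod4$.
The odd Weil representation of $\Sp_4(\F_p)$ restricts to the space of odd functions on $\F_p^2$.
This is a sum of irreducible principal series of $\SL_2(\F_p)$, so $(\mathrm A_p)$ is false.
\end{itemize}
\end{remark}

\part{Theta series and tempered representations}

In this part, we show that forms of weight $1/2$ obstruct strong convergence (Proposition \ref{prop:nontempered}).
We then construct such forms under two local conditions (Theorem \ref{thm:global}).

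\section{Setup}

\subsection{Notations}

\begin{itemize}
\item $\psi=\psi_p$ is the standard character of $\Q_p$ with kernel $\Z_p$, normalized by $\prod_p\psi_p(x)=e^{-2\pi ix}$ for $x\in\Q$.
\item $H_p=\SL_2(\Z_p)$, and $H_p(m)$ is its principal congruence subgroup of level $p^m$.
\item $u(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $\bar u(c)=\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$.
\item $B(m)$ and $\bar U(m)$ are the upper triangular and the lower unipotent subgroups of $H_p(m)$.
For $m\ge1$, multiplication $B(m)\times\bar U(m)\to H_p(m)$ is bijective.
\item $e,h,f$ is the standard basis of $\fsl_2$.
We use the same letters for their images in $\fg=\mathrm{Lie}(G)$ under $\varphi$.
\item $K_p=G(\Z_p)$, for a fixed matrix realization of $G$.
\item Representations of profinite groups are smooth and non-zero.
Two of them \emph{meet} if they have a common irreducible constituent.
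\end{itemize}

\subsection{Weil representations}\label{sec:weil}

We recall some facts from \cite{Wei64} and \cite[\S2]{Gel76}.
For $t\in\Q_p^\times$, let $\omega_{p,t}$ be the Weil representation of the metaplectic cover of $\SL_2(\Q_p)$ on $\cS(\Q_p)$ attached to $x\mapsto\psi(tx^2)$.
It is the sum of its even part $\omega_{p,t}^+$ and its odd part $\omega_{p,t}^-$, whose isomorphism classes depend only on the square class of $t$.
By the usual splittings, we regard them as representations of $H_p$ for odd $p$, and of $H_2(2)$ for $p=2$.
Write $\hat\phi(y)=\int\phi(x)\psi(xy)\,dx$.
On $H_p(m)$ with $m\ge5$, we have
\begin{equation}\label{eq:weil}
\begin{gathered}
\omega_{p,t}(u(b))\phi(x)=\psi(tbx^2)\phi(x),\qquad
\omega_{p,t}(\diag(a,a^{-1}))\phi(x)=\phi(ax),\\
(\omega_{p,t}(\bar u(c))\phi)^\wedge(y)=\psi(-cy^2/4t)\,\hat\phi(y).
\end{gathered}
\end{equation}

Suppose that $p$ is odd and $t\in p^{-j}\Z_p^\times$ with $j\ge0$.
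The space $W_t=\C[\Z_p/p^j\Z_p]\subset\cS(\Q_p)$ is stable under $H_p$, and it is a Weil representation of $\SL_2(\Z/p^j\Z)$.
On $W_t$, the first formula of \eqref{eq:weil} holds for all $b\in\Z_p$, and the second holds up to a sign for all $a\in\Z_p^\times$.
The representation $\End(W_t)$ is the permutation representation on $(\Z/p^j\Z)^2$.

For a positive rational number $t$, let $\omega_t=\otimes_p\omega_{p,t}$ act on $\cS(\A_f)$, and put
\[
\theta_\phi(\tau)=\sum_{x\in\Q}\phi(x)e^{2\pi itx^2\tau}\qquad(\phi\in\cS(\A_f)).
\]
This series is holomorphic at every cusp, and it is non-zero if $\phi$ is even and non-zero.
It satisfies
\begin{equation}\label{eq:theta}
\theta_\phi(\delta\tau)=J(\delta,\tau)\,\theta_{\omega_t(\delta)^{-1}\phi}(\tau)\qquad(\delta\in\Gamma(4)).
\end{equation}

\subsection{Local conditions}\label{sec:conditions}

\begin{condition}
We consider the following conditions on $\varphi\colon\SL_2\to G$.
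\begin{itemize}
\item[$(\mathrm A_p)$] The prime $p$ is odd and $\varphi(H_p)\subset K_p$.
For every finite dimensional representation $\rho$ of $K_p$, there is an integer $i$ such that $\rho\circ\varphi$ meets $\omega_{p,t}$ for all $t\in p^i\Z_p^\times$.
\item[$(\mathrm B_p)$] There is a compact set $C\subset G(\Q_p)$ with the following property.
For every linear form $\xi$ on $\fg(\Q_p)$ and every $t\in\Q_p^\times$, there is $g\in C$ such that $\eta=\xi\circ\Ad(g)$ satisfies
\begin{equation}\label{eq:nilpotent}
\eta(e)=\eta(h)=0,\qquad\eta(f)\in\{tx^2\mid x\in\Q_p\}.
\end{equation}
\end{itemize}
\end{condition}

Suppose that $\varphi$ factors through a $\Q_p$-homomorphism $G_0\to G$.
By pulling back $\xi$, we see that $(\mathrm B_p)$ for $G_0$ implies $(\mathrm B_p)$ for $G$.
The same holds for $(\mathrm A_p)$ if $G_0(\Z_p)$ maps into $K_p$.

\section{Non-temperedness in weight $1/2$}

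It is classical that square-integrable holomorphic forms of weight $1/2$ are non-tempered.
We need a version which is uniform in the coefficients.

\begin{proposition}\label{prop:nontempered}
Let $\Lambda\subset\Gamma(4)$ have finite index, and let $\{\sigma_n\}$ be a sequence of finite dimensional unitary representations with $\cM(\Lambda,\sigma_n)\ne0$.
Then $\limsup_n\|\sigma_n(z)\|>\|\lambda_\Lambda(z)\|$ for some $z\in\C[\Lambda]$.
\end{proposition}

\begin{proof}
Take $0\ne F_n\in\cM(\Lambda,\sigma_n)$.
The function $\nu_n(\tau)=(\im\tau)^{1/4}\|F_n(\tau)\|$ is $\Lambda$-invariant.
The complement $\Omega$ of the $\SL_2(\Z)$-translates of $\{\im\tau>1\}$ is compact modulo $\Lambda$, and we normalize $F_n$ by $\max_\Omega\nu_n=1$.
For $\delta\in\SL_2(\Z)$, the map $F_n^\delta$ is bounded on $\im\tau\ge1$ and has norm at most $1$ on $\im\tau=1$.
The maximum principle gives
\begin{equation}\label{eq:cusp}
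\nu_n(\delta\tau)\le(\im\tau)^{1/4}\qquad(\im\tau\ge1).
\end{equation}
In particular, the maps $F_n$ are locally bounded uniformly in $n$.

Let $\pi$ be the representation of $\Lambda$ on a Hilbert space ultraproduct of the $V_{\sigma_n}$ along a free ultrafilter, and let $F(\tau)$ be the class of $(F_n(\tau))_n$.
By Cauchy's estimates, $F$ is holomorphic and non-zero.
It satisfies \eqref{eq:modular} for $\pi$.
We replace $\pi$ by its restriction to the closed span of the values of $F$, which is separable.

Let $\widetilde H$ be the double cover of $\SL_2(\R)$, consisting of the pairs $(g,\kappa)$ with $\kappa$ a holomorphic square root of $c\tau+d$.
Embed $\Lambda$ in it by $\delta\mapsto(\delta,J(\delta,\cdot))$, and put $\Phi(g,\kappa)=\kappa(i)^{-1}F(gi)$.
By \eqref{eq:cusp} and $\int_1^\infty y^{-3/2}\,dy<\infty$, the function $\Phi$ is a non-zero vector of $\Pi=\Ind_\Lambda^{\widetilde H}\pi$.
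It transforms by a character $\chi$ of the inverse image $\widetilde{\SO}(2)$ of $\SO(2)$.
Let $a_r$ be the one-parameter subgroup above $\diag(e^r,e^{-r})$.
In the disc model, the mean value property of holomorphic maps reads
\[
\int_{\widetilde{\SO}(2)}\Phi(xla_r)\,\overline{\chi(l)}\,dl=(\cosh r)^{-1/2}\,\Phi(x).
\]
Therefore $\langle\Pi(a_r)\Phi,\Phi\rangle=(\cosh r)^{-1/2}\|\Phi\|^2$.

If the assertion is false, then $\pi$ is weakly contained in $\lambda_\Lambda$.
By the continuity of induction \cite[Theorem F.3.5]{BHV08}, $\Pi$ is weakly contained in the regular representation of $\widetilde H$.
By \cite[Theorem 2]{CHH88}, its $\widetilde{\SO}(2)$-finite matrix coefficients are bounded by multiples of Harish-Chandra's function $\Xi(a_r)\ll(1+r)e^{-r}$.
This is a contradiction for large $r$.
\end{proof}

\section{Construction of modular forms}

\subsection{The orbit method at a fixed prime}

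Fix a prime $p$.
Let $L$ be a lattice in a Lie algebra over $\Q_p$ with $[L,L]\subset p^2L$, so that $\exp L$ is a uniform pro-$p$ group.
We use the following consequence of Kirillov's character formula, due to Howe \cite{How77} and, for $p=2$, to Jaikin-Zapirain \cite{JZ06}; see \cite[\S2]{BS08}.
For every finite dimensional representation $\rho$ of $\exp L$, we have
\begin{equation}\label{eq:kirillov}
\tr\rho(\exp X)=\sum_{\chi}c_\rho(\chi)\,\chi(X)\quad(X\in2L),\qquad c_\rho(\chi)\ge0,
\end{equation}
where $\chi$ runs over finitely many characters of the additive group $2L$.
Recall also that the exponential map of a uniform group preserves the normalized Haar measures.

\begin{lemma}\label{lem:borel}
Let $m\ge5$, and let $\sigma$ be an irreducible representation of $H_p(m)$ with a non-zero $B(m)$-fixed vector.
Then there is $t\in\Q_p^\times$ such that $\sigma$ occurs in both $\omega_{p,t}^+$ and $\omega_{p,t}^-$.
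\end{lemma}

\begin{proof}
The representation $\sigma$ embeds in $I=\Ind_{B(m)}^{H_p(m)}1$, and every character of $\bar U(m)$ occurs exactly once in $I$.
Take one which occurs in $\sigma$, and write it as $\chi(\bar u(c))=\psi(-c/4t)$ with $4t\in p^m\Z_p$.
By \eqref{eq:weil}, the linear form
\[
\ell(\phi)=\int_{1+p^m\Z_p}\phi(p^{-3}a)\,da
\]
is $B(m)$-invariant, so it defines an intertwining map $\omega_{p,t}^\pm\to I$.
For large $r$, let $\phi$ be the function equal to $\psi(-x)\pm\psi(x)$ on $p^{-r}\Z_p$ and to $0$ elsewhere.
Its Fourier transform is supported near $\{1,-1\}$, so $\phi$ is a $\chi$-eigenvector in $\omega_{p,t}^\pm$.
Since $\psi(2p^{-3})\ne\pm1$, we have $\ell(\phi)\ne0$.
Thus the image of $\omega_{p,t}^\pm$ contains the $\chi$-eigenline of $I$, and hence it contains $\sigma$.
\end{proof}

\begin{lemma}\label{lem:bad}
Assume $(\mathrm B_p)$, and let $K'\subset G(\Q_p)$ be an open compact subgroup.
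There is $m\ge5$ such that $\varphi_g(H_p(m))\subset K'$ for all $g\in C$ and the following holds.
For every finite dimensional representation $\rho$ of $K'$ and every $t\in\Q_p^\times$, there is $g\in C$ such that $\rho\circ\varphi_g$ meets both $\omega_{p,t}^+$ and $\omega_{p,t}^-$ on $H_p(m)$.
\end{lemma}

\begin{proof}
Put $\fl_m=p^m\fsl_2(\Z_p)$.
Choose $L\subset\fg(\Q_p)$ as above with $\exp L\subset K'$, and $m_0\ge5$ with $\Ad(g)\fl_{m_0}\subset2L$ for all $g\in C$.
Set $m_1=m_0+1$.
Choose $m\ge m_1+2$ so that each of the finitely many representations $\omega_{p,t}^\pm$ has a non-zero $H_p(m)$-fixed vector.

Take a linear form $\xi$ with $c_\rho(\psi\circ\xi)>0$.
By $(\mathrm B_p)$, there is $g\in C$ such that $\eta=\xi\circ\Ad(g)$ satisfies $\eta(e)=\eta(h)=0$ and $\eta(f)=-x^2/4t$ for some $x$.
By the positivity in \eqref{eq:kirillov}, the character of $\rho\circ\varphi_g$ on $\fl_{m_1}$ has a positive Fourier coefficient at $\psi\circ\eta$.
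Hence the same is true for some irreducible constituent $\sigma$ of $\rho\circ\varphi_g|_{H_p(m_0)}$.
The other Fourier coefficients of $\sigma$ on $\fl_{m_1}$ are non-negative, by \eqref{eq:kirillov} for $H_p(m_0)$.
Integrating the character of $\sigma$ over subgroups, we find that $\sigma$ has a non-zero $B(m_1)$-fixed vector and contains the character $\bar u(c)\mapsto\psi(c\,\eta(f))$ of $\bar U(m_1)$.

If $\eta(f)\in p^{-m_1-2}\Z_p$, then $\psi\circ\eta$ is trivial on $\fl_m$.
In this case $\sigma$ has a non-zero $H_p(m)$-fixed vector, and we are done.
Suppose that $\eta(f)\notin p^{-m_1-2}\Z_p$.
By Lemma \ref{lem:borel}, one constituent of $\sigma|_{H_p(m_1)}$ occurs in both $\omega_{p,t'}^\pm$ for some $t'$.
All the constituents are conjugate under $H_p(m_0)$, so they all occur there.
By \eqref{eq:weil}, we get $\eta(f)\in-y^2/4t'+p^{-m_1}\Z_p$ for some $y$.
Since $1+p^3\Z_p$ consists of squares, $t$ and $t'$ have the same square class.
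This proves the lemma.
\end{proof}

\subsection{Globalization}

\begin{theorem}\label{thm:global}
Let $G$ be a simply connected almost $\Q$-simple group and $\varphi\colon\SL_2\to G$ a non-trivial $\Q$-homomorphism.
If $(\mathrm A_p)$ holds for almost all $p$ and $(\mathrm B_p)$ holds for all $p$, then the conclusion of Theorem \ref{thm:forms} holds.
\end{theorem}

\begin{proof}
After shrinking $K$, we may suppose that $K=\prod_pK_p'$.
Take a finite set $S\ni2$ of primes outside which $K_p'=K_p$ and $(\mathrm A_p)$ holds.
For $p\in S$, let $C_p$ and $m_p$ be as in Lemma \ref{lem:bad}, and put $N=\prod_{p\in S}p^{m_p}$.
The compact set $\prod_{p\in S}C_p\subset G(\A_f)$ meets finitely many cosets $Kg$.
By strong approximation \cite[Theorem 7.12]{PR94}, these cosets have a set of representatives $\cF\subset G(\Q)$.
Then $\varphi_\gamma(\Gamma(N))\subset K$ for $\gamma\in\cF$.

We may suppose that $\rho$ is irreducible, and we write its contragredient as $\rho^\vee=\otimes_p\rho_p$.
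For $p\notin S$, let $i_p$ be the integer given by $(\mathrm A_p)$ for $\rho_p$.
When $\rho_p$ is trivial, we take $i_p=0$.
Set
\[
t=\prod_{p\notin S}p^{i_p}.
\]
For every $p\notin S$, the representation $\rho_p\circ\varphi$ meets $\omega_{p,t}^+$ or $\omega_{p,t}^-$.
For almost all $p$, we take the common constituent to be the line spanned by the characteristic function of $\Z_p$.
For $p\in S$, apply Lemma \ref{lem:bad} to $\rho_p$ and this $t$.
We obtain $g=(g_p)_{p\in S}$, and we let $\gamma\in\cF$ represent $Kg$.

We can choose the sign at $p=2$ so that the product of all the signs is $+$.
Hence there is a non-zero $\Gamma(N)$-map $T$ from $\rho^\vee\circ\varphi_\gamma$ to the even part of $\omega_t$.
Define $F\colon\HH\to V_\rho$ by $\langle F(\tau),v\rangle=\theta_{Tv}(\tau)$ for $v\in V_\rho^\vee$.
By \eqref{eq:theta}, $F$ is a non-zero element of $\cM(\Gamma(N),\rho\circ\varphi_\gamma)$.
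\end{proof}

\part{Verification of the local conditions}

In this part, we verify $(\mathrm A_p)$ and $(\mathrm B_p)$ for the four cases of \S\ref{sec:cases}.
For $(\mathrm A_p)$, we use unipotent subgroups normalized by $\varphi(H_p)$.
They exist at almost all primes even when they do not exist over $\Q$.
The argument for $(\mathrm B_p)$ also works at the places where $G_1$ has rank one.

\section{Setup}

We denote by $\fo_v$ the ring of integers of $k_v$ for a finite place $v$ of $k$.

\begin{lemma}\label{lem:SL3}
In Case {\rm(I)}, $\varphi$ extends for every $p$ to a $\Q_p$-homomorphism $\SL_3\to G$, where $\SL_2$ is the upper left block.
For almost all $p$, the extension can be chosen to map $\SL_3(\Z_p)$ into $K_p$.
\end{lemma}

\begin{proof}
We may suppose that $G_1$ is exceptional.
For $v\mid p$, take a maximal $k_v$-torus in the Levi subgroup centralizing $\beta^\vee$ which contains a maximal $k_v$-split torus, and order the roots compatibly.
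By \cite{Tit66}, $G_1$ is quasi-split over $k_v$ or has index ${}^1E_{6,2}^{16}$ or $E_{7,4}^9$.
In each case, $\alpha$ is fixed by the Galois action on the diagram and is orthogonal to the anisotropic kernel.
Thus $\alpha$ and $\beta$ are defined over $k_v$.
They generate a split subgroup of type $A_2$, and we use $\SL_3(\Q_p)\subset\prod_{v\mid p}\SL_3(k_v)$.
For almost all $v$, the Levi subgroup has a Borel pair over $\fo_v$, and the construction can be made over $\fo_v$.
\end{proof}

Hence, in Case (I), it suffices to treat $G=\SL_3$ over $\Q$.
The next lemma was used to define $\varphi$ in Case (II).

\begin{lemma}\label{lem:quadratic}
An isotropic quadratic space $V$ over $k$ of dimension at least $7$ has a non-degenerate isotropic ternary subspace whose orthogonal complement $V'$ is isotropic at every finite place.
\end{lemma}

\begin{proof}
Let $V_1$ be the orthogonal complement of a hyperbolic plane.
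We take $V'=w^\perp\subset V_1$ for an anisotropic vector $w\in V_1$.
If $\dim V\ge8$, any $w$ will do.
Suppose that $\dim V_1=5$.
At an odd place where $V_1$ has a unimodular lattice, every hyperplane contains a unimodular ternary lattice, and hence an isotropic vector.
At each of the remaining finite places, $V_1$ contains a hyperbolic plane.
We choose $w$ by weak approximation, close to an anisotropic vector orthogonal to that plane.
\end{proof}

\section{Condition $(\mathrm A_p)$}

\begin{proposition}\label{prop:A}
In Cases {\rm(I)--(IV)}, $(\mathrm A_p)$ holds for almost all $p$.
\end{proposition}

The proof occupies this section.
As in \cite{MdlS24}, we restrict a representation to an abelian unipotent subgroup and induce from the stabilizer of a character.

\subsection{Preliminaries for the proof}\label{sec:prelim}

We discard finitely many primes.
Then $p$ is unramified in $k$, and $K_p=\prod_{v\mid p}K_v$ with $K_v=G_1(\fo_v)$ hyperspecial.
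Write $K_v(j)$ for the subgroup of level $p^j$, and $\F_q$ for the residue field.
For large $p$, the group $G_1(\F_q)$ is quasi-simple, and its Lie algebra is an irreducible $\F_p[G_1(\F_q)]$-module; see \cite[\S\S11--13]{Ste68}.
Indeed, the Frobenius twists of the adjoint module are irreducible and pairwise non-isomorphic.
It follows that, for $j\ge1$,
\begin{equation}\label{eq:normal}
\text{any unipotent element of $K_v(j-1)\setminus K_v(j)$ normally generates $K_v(j-1)/K_v(j)$}
\end{equation}
in $K_v/K_v(j)$.

To prove $(\mathrm A_p)$, we may suppose that $\rho$ is irreducible and non-trivial.
Let $j\ge1$ be minimal such that $\prod_{v\mid p}K_v(j)$ acts trivially, and fix $v$ such that $K_v(j-1)$ acts non-trivially.
Then $\rho\circ\varphi$ factors through $\bar H=\SL_2(\Z/p^j\Z)$.
By \eqref{eq:normal}, every root subgroup of $K_v$ has a character of order $p^j$ which occurs in $\rho$.

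Let $A\subset K_v$ be an abelian subgroup normalized by $\varphi(H_p)$.
Take a character $\xi$ of $A$ with non-zero eigenspace $V_\xi$, and let $R\subset\bar H$ be its stabilizer.
The translates of $V_\xi$ span $\Ind_R^{\bar H}V_\xi$.
By Frobenius reciprocity, for $0\le i\le j$ and $t\in p^{-i}\Z_p^\times$,
\begin{equation}\label{eq:mackey}
\text{$\rho\circ\varphi$ meets $\omega_{p,t}$ if $V_\xi$ and $W_t$ meet on $R$.}
\end{equation}

The $H_p$-modules $\fsl_2(\Z_p)$, $\mathrm{Sym}^2\Z_p^2$, $\Z_p^3$, and $\wedge^2\Z_p^3$ are isomorphic.
We say that $\xi$ is \emph{split} if its restriction to some submodule of $A$ isomorphic to $\fsl_2(\Z_p)$ is $X\mapsto\psi(p^{-j}\tr(XY))$, where $-\det Y$ is a non-zero square modulo $p$.
For $\mathrm{Sym}^2\Z_p^2$, this means that the binary quadratic form defining the character is hyperbolic modulo $p$.

\begin{lemma}\label{lem:split}
If a split character occurs in $\rho$, then $\rho\circ\varphi$ meets $\omega_{p,t}$ for all $t\in p^{-j}\Z_p^\times$.
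\end{lemma}

\begin{proof}
After a conjugation in $\bar H$, the matrix $Y$ is diagonal and $R$ is contained in the diagonal torus.
The functions in $W_t$ supported on the units form the regular representation of this torus.
Hence \eqref{eq:mackey} applies.
\end{proof}

\subsection{Case (I)}

Let $G=\SL_3$, and let $A\simeq\Z_p^2$ be generated by the root groups $U_{13}$ and $U_{23}$.
A character of $A$ of order $p^j$ occurs in $\rho$.
After a conjugation by $H_p$, it is trivial on $U_{13}$, and its stabilizer is $R=\{u(b)\}$.
Its eigenspace contains a character $u(b)\mapsto\psi(tb)$ with $t\in p^{-i}\Z_p^\times$ and $0\le i\le j$.
Conjugating by the diagonal matrices of $\SL_3(\Z_p)$, we may replace $t$ by any element of $p^{-i}\Z_p^\times$.
The characteristic function of $1+p^i\Z_p$ in $W_t$ has the same character.
Thus $(\mathrm A_p)$ follows from \eqref{eq:mackey}.

\subsection{Cases (II), (III), and (IV)}

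For almost all $v$, Morita equivalence identifies $K_v$ with the spin, symplectic, or special unitary group of a unimodular $\cO$-lattice
\[
\mathbb V=(\Z_p^m\otimes M)\perp\mathbb V',
\]
on which $H_p$ acts through $\Z_p^m$.
Here $m=3$ in Cases (II) and (III), and $m=2$ in Case (IV).
In the first two situations, $\cO=\fo_v$.
In the unitary situation, $\cO$ is an \'etale quadratic $\fo_v$-algebra, possibly $\fo_v\times\fo_v$, and we scale the form so that $M$ is hermitian.
In Case (III), we have $\rk M=d$ and $\rk\mathbb V'=d(n-3)$, where $d$ is the degree of $D$.
Our assumptions therefore leave the following possibilities.
\begin{itemize}
\item[(a)] $\mathbb V$ is quadratic, $m=3$, and $\rk\mathbb V'\ge4$.
\item[(b)] $\mathbb V$ is symplectic or hermitian, $m=3$, and $\rk\mathbb V'\ge2$.
\item[(c)] $\mathbb V$ is hermitian, $m=3$, $\mathbb V'=0$, and $\rk M\ge2$.
\item[(d)] $\mathbb V$ is skew-hermitian, $m=2$, $\mathbb V'=0$, and $\rk M\ge3$.
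\end{itemize}

\subsubsection{The situations {\rm(a)} and {\rm(b)}}

Take a hyperbolic pair $x,x'$ in $\mathbb V'$, and put $\mathbb V_0=\langle x,x'\rangle^\perp\subset\mathbb V$.
The unipotent radical $U\subset K_v$ of the stabilizer of $\cO x$ is normalized by $H_p$.

In (a), we take $A=U\simeq\mathbb V_0$.
A character of order $p^j$ occurs, and it is given by a vector $y\in\mathbb V_0$ which is non-zero modulo $p$.
Choose $a\in M$ of unit norm.
The orthogonal complement of $\fo_v^3\otimes a$ in $\mathbb V_0$ has rank at least $2$, so it represents every element of $\F_q$.
Since $\rk\mathbb V_0\ge5$, the group $\Spin(\mathbb V_0)(\F_q)$ is transitive on the non-zero vectors of each norm.
Hence we can give the component of $y$ in $\F_q^3\otimes a$ any prescribed non-zero value.
In particular, we can make the character split on $\Z_p^3\otimes a$.

In (b), $U$ is a Heisenberg group with center $Z\simeq\fo_v$ and $U/Z\simeq\mathbb V_0$.
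Its commutator pairing is, up to a unit, the symplectic form or the imaginary part of the hermitian form.
Take a basis vector $a$ of $M$.
The pairing vanishes on the direct summand $\Z_p^3\otimes a$, whose exponential is therefore an abelian subgroup $A$ normalized by $H_p$.
A character of $Z$ of order $p^j$ occurs in $\rho$, and its composite with the commutator is a perfect pairing on $\mathbb V_0/p^j\mathbb V_0$.
Conjugating by $U$ inside its eigenspace, we see that every character of $A/p^jA$ occurs.

In both situations, Lemma \ref{lem:split} applies.

\subsubsection{The situations {\rm(c)} and {\rm(d)}}

Take a hyperbolic pair $a,a'$ in $M$.
Let $U$ be the unipotent radical of the stabilizer of $\cO^m\otimes a$, and let $A$ be its center.
Then $A$ is the group of hermitian $m\times m$ matrices over $\cO$.
The Levi subgroup contains $\SL_m(\cO)$, which acts by $X\mapsto gX\,{}^t\bar g$, and $H_p$ acts by the same formula through $\Z_p^m$.
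A character
\[
\xi_Y(X)=\psi\bigl(p^{-j}\Tr\tr(XY)\bigr),\qquad\Tr=\Tr_{k_v/\Q_p},
\]
occurs in $\rho$, where $Y$ is hermitian and non-zero modulo $p$.
We may move $Y$ by $\SL_m(\cO)$.

Consider (c).
We can arrange that $Y_{12}\not\equiv0\bmod p$, and then, by a diagonal matrix, that $Y_{12}\not\equiv\overline{Y_{12}}\bmod p$.
Hence there is $c\in\cO$ with $\bar c=-c$ such that $\xi_Y$ has order $p^j$ on $c\wedge^2\Z_p^3\subset A$.
Since $\SL_3(\F_p)$ is transitive on the non-zero alternating forms, a conjugation by $\SL_3(\Z_p)$ makes $\xi_Y$ split.

Consider (d).
For $c\in\fo_v$, the restriction of $\xi_Y$ to $c\,\mathrm{Sym}^2\Z_p^2$ is given by the binary form
\[
Q_c(x)=\Tr(c\;{}^txYx)\qquad(x\in\Z_p^2).
\]
The following computations are modulo $p$.
If $\cO=\fo_v\times\fo_v$, or if $Y$ has rank two, we can make $Y$ antidiagonal with $Y_{12}+Y_{21}\ne0$.
Then $Q_c$ is hyperbolic for a suitable $c$.
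Otherwise, $\cO/p\cO=\F_{q^2}$ and $Y$ has rank one.
For any prescribed $w\in\F_{q^2}$, we can then arrange that
\[
{}^txYx=(x_1+wx_2)(x_1+\bar wx_2).
\]
If $q>p$, take $w\in\F_q\setminus\F_p$, and take $c$ with $\Tr c=0$ and $\Tr(cw)\ne0$.
Again $Q_c$ is hyperbolic.
In all these cases, Lemma \ref{lem:split} applies.
If $q=p$, take $w\notin\F_p$, so that $Q_1$ is anisotropic.
The next lemma treats this case and completes the proof of Proposition \ref{prop:A}.

\begin{lemma}
In the situation {\rm(d)}, suppose that $\fo_v=\Z_p$, that $\cO/p\cO=\F_{p^2}$, and that $Q_1$ is anisotropic modulo $p$.
Then $\rho\circ\varphi$ meets $\omega_{p,t}$ for all $t\in p^{-j}\Z_p^\times$.
\end{lemma}

\begin{proof}
The group $H_p$ fixes the alternating part of $Y$.
Hence the stabilizer $R$ of $\xi=\xi_Y$ is the reduction of the torus $\SO(Q_1)(\Z_p)$.
It is isomorphic to the norm one subgroup of $(\cO/p^j\cO)^\times$, which is cyclic of order $p^j+p^{j-1}$.
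We count the characters of $R$ in $W_t$ and in $V_\xi$.
By the Cauchy--Schwarz inequality, a representation $E$ of $R$ contains at least
\begin{equation}\label{eq:count}
(\dim E)^2/\dim\End_R(E)
\end{equation}
distinct characters.
The number of orbits of $R$ on $(\Z/p^j\Z)^2\simeq\cO/p^j\cO$ is $1+\sum_{i=1}^j(p^i-p^{i-1})=p^j$.
Therefore $W_t$ contains $p^j$ distinct characters.

Let $x_+$ and $x_-=\overline{x_+}$ be an eigenbasis of $\cO^2$ for the torus, with eigenvalues $\zeta$ and $\bar\zeta$.
The form $Y$ is diagonal in this basis.
After interchanging $x_+$ and $x_-$ if necessary, $\xi$ has order $p^j$ on the group $Z\subset A$ of transvections along $x_+\otimes a$.
Since $\rk M\ge3$, there is $b\in\langle a,a'\rangle^\perp$ of unit norm.
The Eichler transformations attached to $x_+\otimes a$ and $s\,x_-\otimes b$ $(s\in\cO)$ generate a Heisenberg group $U_0\subset U$ with center $Z$.
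Its commutator pairing is perfect, because $x_-\otimes b$ has unit norm.
The torus normalizes $U_0$ and multiplies $s$ by $\bar\zeta^{\,2}$.

The group $U_0$ commutes with $A$, so it preserves $V_\xi$.
By the Stone--von Neumann theorem, $V_\xi=E\otimes E'$, where $E$ is the Heisenberg representation of dimension $p^j$.
As $R$ is cyclic, this is also a tensor product of representations of $R$.
The space $\End(E)$ has a basis indexed by $\cO/p^j\cO$, which $R$ permutes through its subgroup of squares.
Thus $\dim\End_R(E)\le2p^j$.
By \eqref{eq:count}, $V_\xi$ contains at least $p^j/2$ distinct characters.
Since $p^j+p^j/2>|R|$, the representations $W_t$ and $V_\xi$ meet on $R$, and \eqref{eq:mackey} applies.
\end{proof}

\section{Condition $(\mathrm B_p)$}

\begin{proposition}\label{prop:B}
In Cases {\rm(I)--(IV)}, $(\mathrm B_p)$ holds for every prime $p$.
\end{proposition}

There are finitely many square classes $t$, and \eqref{eq:nilpotent} is preserved when $\xi$ is multiplied by a square.
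The set of non-zero $\xi$ is compact modulo squares.
Hence it is enough to fix $t$ and $\xi_0\ne0$, and to solve \eqref{eq:nilpotent} with bounded $g$ for all $\xi$ near $\xi_0$.
We are free to replace $\xi_0$ by a conjugate.

We call $z\in\fg(\Q_p)$ \emph{full} if its component at every $v\mid p$ is non-zero.
The conjugates of a full element span $\fg(\Q_p)$, because their span is an ideal.
Therefore some conjugate of $\xi_0$ does not vanish on it.

\subsection{Cases (I), (II), and (III)}

\begin{lemma}\label{lem:criterion}
Condition $(\mathrm B_p)$ follows from the following two assumptions.
\begin{itemize}
\item[(1)] There is a full element $z$ with $[e,z]=0$ and $[h,z]=cz$, $c\ne0$, such that $z'=[f,z]$ is nilpotent and commutes with $z$.
\item[(2)] For each $a\in\Q_p^\times$, some element of $G(\Q_p)$ acts on $\fsl_2$ as $\Ad(\diag(a,1))$.
\end{itemize}
\end{lemma}

\begin{proof}
We may suppose that $\xi_0(z)\ne0$.
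We have $[e,z']=cz$, and so
\[
\Ad(\exp sz')\,e=e-scz,\qquad\Ad(\exp sz)\,h=h-scz,\qquad\Ad(\exp sz)\,e=e.
\]
Both one-parameter subgroups fix $z$.
Using the first we make $\xi(e)=0$, and then using the second we make $\xi(h)=0$.
The parameters depend continuously on $\xi$ near $\xi_0$.
Finally, finitely many elements from (2) suffice to adjust the square class of $\xi(f)$.
\end{proof}

We check the assumptions in each case.
\begin{itemize}
\item[(I)] For $\SL_3$, take $z=E_{13}$, so that $z'=E_{23}$.
For (2), use $\diag(a,1,a^{-1})$.

\item[(II)] Identify $\fg$ with $\wedge^2V$.
Choose a hyperbolic pair $x,x'$ in $V'\otimes k_v$ at each $v\mid p$.
Take $z=x\wedge w$, where $w$ is a highest weight vector of the ternary summand.
Then $z$ and $z'$ lie in the abelian nilpotent subalgebra $x\wedge x^\perp$.
For (2), use $\diag(a,1,a^{-1})$ on the ternary summand and $\diag(a,a^{-1})$ on $\langle x,x'\rangle$.
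The product has trivial spinor norm, so it lifts to $G(\Q_p)$.

\item[(III)] The eigenvalues of $\mathrm{ad}(h)$ lie in $\{0,\pm2,\pm4\}$.
The eigenvalue $4$ occurs, since the involution of $D$ is non-trivial.
Take a non-zero rational $z$ in that eigenspace.
Then $z'$ has weight $2$, so it is nilpotent, and $[z',z]$ has weight $6$, so it vanishes.
For (2), note that $\varphi$ factors through $\PGL_2$.
This is clear in types $A_r$ and $C_r$.
In type $D_r$, it holds because the cocharacter $\diag(a,1,a^{-1})$ is the coroot $\varepsilon_1+\varepsilon_2$.
\end{itemize}

\subsection{Case (IV)}

Here the assumption (2) can fail, and we obtain all square classes by solving quadratic equations.
Let $\mathcal J$ be $D\otimes\Q_p$ for $\SL_2(D)$, and the space of symmetric elements of $D\otimes\Q_p$ for the unitary group.
Then $u(s)$ and $\bar u(s)$ belong to $G(\Q_p)$ for $s\in\mathcal J$.

\begin{lemma}\label{lem:rank}
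Let $y$ be a linear form on $\mathcal J$ with $y(1)\ne0$.
Then the quadratic form $s\mapsto y(s^2)$ has rank at least $5$ on $\mathcal J$, and at least $4$ on $\ker y$.
\end{lemma}

\begin{proof}
Over $\overline\Q_p$, the Jordan algebra $\mathcal J$ is a product of algebras of $d\times d$ matrices.
On one factor, $y(s)=\tr(Ys)$ with $\tr Y\ne0$.
The rank on this factor is the rank of $s\mapsto Ys+sY$.
It is at least the number of ordered pairs $(i,i')$ with $\mu_i+\mu_{i'}\ne0$, where $\mu_1,\dots,\mu_d$ are the eigenvalues of $Y$.
Since $d\ge3$, we may suppose that $\mu_1+\mu_2+\mu_3\ne0$.
If these three are non-zero, we obtain the three diagonal pairs and at least two others.
Otherwise, we may suppose that $\mu_3=0$ and $\mu_1\ne0$, and we obtain $(1,1)$, $(1,2)$, $(2,1)$, $(1,3)$, $(3,1)$.
The second assertion follows, because $\ker y$ is the orthogonal complement of the anisotropic vector $1$.
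\end{proof}

Put $y(s)=\xi\left(\begin{smallmatrix}0&s\\0&0\end{smallmatrix}\right)$.
For $\eta=\xi\circ\Ad(u(s))$, a matrix computation gives
\[
\eta(e)=y(1),\qquad\eta(h)=\xi(h)-2y(s),\qquad\eta(f)=\xi(f)+\xi(\diag(s,-s))-y(s^2).
\]
There are analogous formulas for $\bar u(s)$, with $e$ and $f$ interchanged.
Recall that a non-degenerate quadratic form of rank at least $4$ over $\Q_p$ represents every element of $\Q_p$.
By scaling, it represents the elements of a bounded set by bounded vectors.

Since $f$ is full, we may suppose that $\xi_0(f)\ne0$.
By Lemma \ref{lem:rank}, $s\mapsto\xi_0(\Ad(\bar u(s))e)$ is then a quadratic polynomial whose quadratic part has rank at least $5$.
It takes every value, so after a further conjugation we may suppose that $\xi_0(e)=-t$.
For $\xi$ near $\xi_0$, the number $\xi(e)$ stays in the square class of $-t$.
Consider the polynomial
\[
P_\xi(s)=\eta(h)^2+4\,\eta(e)\,\eta(f).
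\]
Its quadratic part is $4\bigl(y(s)^2-y(1)y(s^2)\bigr)$.
By Lemma \ref{lem:rank}, there is a four dimensional subspace of $\mathcal J$ on which this is non-degenerate for $\xi=\xi_0$.
For $\xi$ near $\xi_0$, its restriction to that subspace differs from the one for $\xi_0$ by a linear change of variables close to the identity.
Completing the square, we find a zero $s$ of $P_\xi$ which is bounded independently of $\xi$.

For this $s$, conjugate $\eta$ further by $u(\eta(h)/2\eta(e))\in\SL_2(\Q_p)$.
The values at $h$ and $f$ become $0$, and the value at $e$ is unchanged.
The Weyl element of $\SL_2$ interchanges $e$ and $-f$, so it brings $\eta$ to the form \eqref{eq:nilpotent}.
This completes the proof of Proposition \ref{prop:B}.

\end{document}
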